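\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,total={160mm,250mm}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\calE}{\mathcal E}
\newcommand{\calN}{\mathcal N}
\newcommand{\calC}{\mathcal C}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ngl}{\varepsilon_h}

\title{The parabolic law of spiral growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Metropolis dynamics of a low-temperature solid-on-solid surface over the infinite
triangular lattice, with one screw dislocation and a small supersaturation $h$. We prove that the surface
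grows at speed $h^2$, up to powers of $\log(1/h)$. This establishes the exponent in the parabolic law of
Burton, Cabrera and Frank (1951) for a microscopic dynamics at fixed positive temperature. The main
ingredient is a lower bound, valid for an arbitrary law of the surface, on the entropy dissipated by a step
that is out of mechanical equilibrium.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how fast a crystal facet grows when a screw dislocation emerges on it. The facet
is a $(2+1)$-dimensional solid-on-solid (SOS) interface, on which atoms condense and evaporate one at a
time. The temperature is low but fixed, the volume is infinite, and the supersaturation $h$ tends to zero.
We first recall the problem informally. Precise statements are in Section~\ref{sec:model}.

\subsubsection*{Spiral growth.}
A perfect facet can only grow by nucleating islands of size $1/h$, at a rate which is exponentially small
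in $1/h$. Real crystals grow far faster. Frank \cite{Frank} explained this by observing that a screw
dislocation is the endpoint of a step which growth never removes. Burton, Cabrera and Frank \cite{BCF} made
the idea quantitative. If a step advances at speed of order $h$ and cannot bend on scales smaller than
$1/h$, then it winds into a spiral which turns once in a time of order $h^{-2}$. Each turn adds one layer,
so the growth speed should be of order $h^2$. This \emph{parabolic law} is one of the basic laws of crystal
growth.

\subsubsection*{Curvature flows and low-temperature dynamics.}
The mathematical theory of spiral growth starts from a deterministic equation of motion for the step. For
forced curvature flow, rotating spirals and asymptotic growth rates are studied in \cite{GIK,FIM,MT}; see
\cite{KarmaPlapp} for a phase-field description. Stochastic lattice models with dislocations have been
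simulated for decades \cite{Gilmer,FBLH}. To our knowledge, not even a lower bound on their speed which is
polynomial in $h$ has been proved.

The obstacle is the motion of a single step at positive temperature. A step is expected to respond linearly
to a force \cite{Spohn}, but it has overhangs and moves through a gas of thermal excitations. For the closely
related interface of the planar Ising model, motion by curvature is known at zero temperature \cite{LST}. At
positive temperature, the mixing time in a box with plus boundary condition was shown to be quasi-polynomial
in \cite{LMST}, and very recently to be polynomial by Ganguly and Gheissari \cite{GG}, with an unspecified
exponent. The parabolic law requires the sharp exponent. It also requires control of infinitely many steps,
which must be kept apart all the way down to the dislocation.

\subsubsection*{Our results.}
Theorem~\ref{thm:main} states that the growth speed is $h^2$ up to logarithmic factors. The central estimate
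is Theorem~\ref{thm:mobility}. It says, roughly, that any law under which some piece of step could lower
the energy by a rigid translation must dissipate entropy at rate at least $h$. To prove it we read the step
as a word, and translate a piece of it by carrying one letter through the word. We then steer the surface
with a height-dependent field, bounded by $h$, which turns the spiral by $60^\circ$ at a time. Each such turn
releases a free energy of about $1/h$, and so takes a time of about $h^{-2}$.

Several tools come from earlier work. We use canonical paths \cite{JS} and the preservation of monotone
densities \cite{PW}. Exchanging two samples on their disagreement clusters goes back to \cite{vdB}, and
is combined with canonical paths in \cite{GS}. Treating an interface separately from bubbles of logarithmic
size is also a feature of \cite{GG}. Our good edges play the role of the cone points of \cite{CIV}.

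We do not remove the logarithms or identify a constant, and the model has no surface diffusion. The proof
uses the triangular lattice in Lemma~\ref{lem:neck}, which fails on $\bbZ^2$ because two steps can touch
there at right-angled corners at no cost in energy.

\subsection{Notation}
Throughout, $q=\log(1/h)$. We write $a\lesssim b$ if $a\le q^Cb$ for an absolute constant $C$ and all
$h<h_0(\beta)$. This notation absorbs constants depending on $\beta$. The Euclidean disc is $B(x,r)$, and
$B(r)$ is centred at the origin. The \emph{chord} of a lattice walk is the graph distance between its ends,
and its \emph{excess} is its length minus its chord.

\section{The model and main results}\label{sec:model}

\subsection{A surface with a screw dislocation}
Consider the hexagonal lattice with unit edges and a vertex $o$ at the origin. Its faces, called
\emph{sites}, form a triangular lattice. The six vectors joining $o$ to the vertices at graph distance two are
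called \emph{letters}. Let $\theta$ be the polar angle, measured from a letter and regarded as a function on
the universal cover of the punctured plane.

\begin{definition}
A \emph{height function} is an integer-valued function $\phi$ on the sites of the cover which increases by
one when $\theta$ increases by $2\pi$. Its gradient $\nabla\phi$ is the flow on the hexagonal lattice which
gives mass $|\phi(x)-\phi(y)|$ to the edge between the sites $x$ and $y$, with the higher site on its left.
We write $|\nabla\phi|$ for the total mass.
\end{definition}

The difference of two height functions is an ordinary function on the triangular lattice. The flow
$\nabla\phi$ has divergence zero except at $o$, where it has unit flux. The formal Hamiltonian is
\[
H(\phi)=\beta|\nabla\phi|-h\sum_x\phi(x).
\]
In the process $(\phi_t)_{t\ge0}$, each height changes by $\pm1$ at rate $\min(1,e^{-\Delta H})$, where
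$\Delta H$ is the resulting change of $H$. We construct it from two Poisson clocks of rate one at each site,
marked with uniform variables. This construction preserves the pointwise order and commutes with adding an
integer.

\subsection{Main results}

\begin{theorem}\label{thm:main}
There are constants $\beta_0,C$ with the following property. Let $\beta\ge\beta_0$, $0<h<h_0(\beta)$ and
$\phi_0=\fl{\theta/2\pi}$. Then almost surely, for every site $x$,
\[
\frac{h^2}{\log^C(1/h)}\le\liminf_{t\to\infty}\frac{\phi_t(x)}t
\le\limsup_{t\to\infty}\frac{\phi_t(x)}t\le h^2\log^C(1/h).
\]
\end{theorem}

The theorem follows from two finite-time bounds. Put $\rho=q^3/h$ and $D=\lceil q^4\rceil$, and let
\[
u_0(x)=\frac{\theta(x)}{2\pi}-\frac{(|x|-\rho)_+}{\rho}.
\]
The height function $\fl{u_0}$ is a spiral mound with terraces of width $\rho$.

\begin{proposition}\label{prp:lower}
There is a time $T$ with $h^{-2}\le T\lesssim h^{-2}$ such that, if $\phi_0\ge\fl{u_0}$, then
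$\bbP(\phi_T(x)<\fl{u_0(x)}+D)\le h^{100}$ for all $x$.
\end{proposition}

\begin{proposition}\label{prp:upper}
There is a time $T'$ with $h^{-2}\lesssim T'\le h^{-2}$ such that, if $\phi_0\le\fl{\theta/2\pi}$, then
$\bbP(\phi_{T'}(x)>\fl{\theta(x)/2\pi}+10D)\le h^{100}$ for all $x$.
\end{proposition}

\subsection*{Organization of the paper}
Section~\ref{sec:finite} introduces auxiliary reversible dynamics and a local surgery estimate.
Section~\ref{sec:mobility} proves the bound on the dissipation, and Section~\ref{sec:eq} locates the steps in
equilibrium. Propositions~\ref{prp:lower} and~\ref{prp:upper} are proved in Sections~\ref{sec:lower}
and~\ref{sec:upper}. The iteration which turns them into Theorem~\ref{thm:main} is in
Appendix~\ref{app:iteration}.

\section{The finite-volume dynamics}\label{sec:finite}

This section fixes the scales and sets up the reversible processes with which $\phi_t$ will be compared.

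\subsection{Scales and lattice geometry}
We choose absolute constants $c_0$ small, $K$ large, $\kappa$ small, $\delta$ small and $A$ large, in this
order. Then we take $\beta$ large and $h$ small. Once $c_0$ and $K$ are fixed, $c$ and $C$ may depend on them,
but on none of the later parameters unless a subscript says so. Set
\[
w=\lceil Aq/\beta\rceil,\qquad r_1=10^4w,\qquad r_0=10^5r_1,\qquad \ell=c_0\beta/h,\qquad L=q^2/h.
\]
Then $e^{Cw}\le h^{-1/10}$. A quantity is \emph{negligible}, and denoted by $\ngl$, if it is at most
$h^{c\delta A-C}$. By the choice of $A$, every negligible quantity below is at most $h^{100}$. An event is
\emph{typical} if its complement has negligible probability.

There are six linear forms $\lambda$, in three opposite pairs, each of which vanishes on two letters and
equals $\pm1$ on the other four. Let $\|z\|$ be the sum of $|\lambda(z)|$ over the three pairs. This norm
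differs from the graph distance $d$ by $O(1)$, and
\begin{equation}\label{eq:norm}
\tfrac2{\sqrt3}|z|\le\|z\|\le\tfrac43|z|.
\end{equation}
Grouping edges in pairs, starting from the sublattice of $o$, we read a walk without backtracking as a word
in the letters. Each letter has $\lambda\ne0$ for exactly two of the three pairs. Hence, if $N_\lambda$
counts the letters of the word with $\lambda=1$,
\begin{equation}\label{eq:excess}
\text{excess}=2\sum_{\text{pairs}}\min(N_\lambda,N_{-\lambda})+O(1).
\end{equation}

\subsection{Pinned measures and monotonicity}
Let $\Lambda$ be a disc of radius at most $h^{-5}$, and let $\Lambda^r$ be the set of points at distance at
least $r$ from its complement. Given height functions $U$ and $\tau$, let $\pi=\pi_U^\tau$ be the measure on
height functions equal to $\tau$ outside $\Lambda$ which is proportional to $e^{-H_U}$, where
\[
H_U(\phi)=\beta|\nabla\phi|+h\sum_{x\in\Lambda}|\phi(x)-U(x)|.
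\]
Only edges adjacent to $\Lambda$ are counted. We call the second term the \emph{potential}, and write
$\pi_U=\pi_U^U$.

The Metropolis dynamics for $\pi^\tau_U$, run with the same clocks, is increasing in its initial condition,
in $U$ and in $\tau$. The increments of the potential are at least $-h$. Therefore $\phi_t$ stays above this
dynamics if it starts above it and stays above $\tau$ on the outer boundary of $\Lambda$.

For a probability measure $\nu=f\pi$, put $g=\sqrt f$ and
\[
\calE=\sum_{y\in\Lambda}\sum_\phi\min\big(\pi(\phi),\pi(\phi+1_y)\big)\big(g(\phi)-g(\phi+1_y)\big)^2 .
\]
Let $\calE_x$ be the part of this sum with $|y-x|\le q^2$, so that $\sum_x\calE_x\lesssim\calE$. Along the
dynamics the relative entropy decreases at rate at least $4\calE$. Thus
\begin{equation}\label{eq:entropy}
\int_0^\infty\calE(\nu_t)\,dt\le\log\sup f_0 .
\end{equation}
By reversibility the density $f_t$ is obtained by applying the semigroup to $f_0$, so a decreasing density
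stays decreasing. In that case the net current across every transition points upwards. Hence $\nu_t$ is
stochastically increasing in $t$ and lies below its limit $\pi$.

\subsection{Steps and short loops}
The \emph{level lines} of level $k$ are the oriented curves bounding $\{\phi\ge k\}$ on the cover. They are
simple, disjoint away from $o$, and their projections sum to $\nabla\phi$. A site of $\Lambda^{3w}$ outside
$B(3w)$ is a \emph{bulk} site. A closed level line is a \emph{short loop} if it has diameter at most $w$ and
encloses only bulk sites. All other level lines are \emph{steps}. Erasing the short loops gives a height
function $\Gamma$, the \emph{skeleton}. We write $\phi=\Gamma+\omega$ and identify $\omega$ with the multiset
of short loops.

We have $\Gamma(x)\ge k$ if and only if some cluster of $\{\phi\ge k\}$, not enclosed by a short loop,
contains $x$ or has $x$ in a hole bounded by a short loop. Thus $\Gamma(x)$ is an increasing function of
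$\phi$, and depends only on $\phi$ in $B(x,2w)$.

Given $\Gamma$, the only constraint on $\omega$ is that no loop crosses another loop or a step, or shares
an edge with one in the opposite direction. Whether a loop is compatible with $\Gamma$ is determined by
$\nabla\Gamma$ on the edges incident to the loop. Erasing a short loop changes the potential by less than its
length. So for a multiset $\mathcal K$ of short loops of total length $k$,
\begin{equation}\label{eq:peierls}
\pi(\mathcal K\subset\omega\mid\Gamma)\le e^{-(\beta-1)k}.
\end{equation}
This remains true after conditioning on the absence of any set of loops, or multiplying the potential by
$t\in[0,1]$.

Given two configurations $\omega,\omega'$, a \emph{cluster} is a connected component of the union of their
loops. A \emph{blob} is a component of the union of the closed interiors. Each blob is the union of the
interiors of the loops of one cluster. Exchanging $\omega$ and $\omega'$ on a cluster preserves the
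constraints and the total length. Exchanging them on a blob also preserves the total potential.

Let $\calN$ be the total mass of those components of $\nabla\phi$ which have mass at least $w/4$, contain
$o$, or reach the boundary of $\Lambda$.

\begin{lemma}\label{lem:mass}
If the radius of $\Lambda$ and $|\nabla U|$ are $\lesssim1/h$, then $\log\pi_U(e^{\calN})\lesssim1/h$.
\end{lemma}

\begin{proof}
Let $Z=\sum_\psi e^{-\beta|\nabla\psi|}$, the sum being over ordinary functions vanishing outside $\Lambda$.
Removing the components counted by $\calN$ leaves the gradient of such a function. At most $C^m$ connected
flows of mass $m$ contain a given vertex. Hence, if $r$ is the radius,
\[
\sum_\phi e^{\calN-H_U}\le Z\exp\big(Cr+C|\Lambda|e^{-\beta w/8}\big).
\]
Under the measure defined by $Z$, the Peierls argument gives $\bbE|\psi(x)|\le1$. Writing $\phi=U+\psi$,
Jensen's inequality gives $\sum_\phi e^{-H_U}\ge Z\exp(-\beta|\nabla U|-h|\Lambda|)$.
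\end{proof}

\subsection{Local surgery}
We identify a walk $P$ with its flow, and write $|P|$ for its length. It is a \emph{trail} of $\phi$ if
$|\nabla\phi-P|=|\nabla\phi|-|P|$. In the next lemma and in Section~\ref{sec:mobility}, $\nu=f\pi$ is an
arbitrary probability measure.

\begin{lemma}\label{lem:surgery}
Let $x\in\Lambda^L$. Let $(P_i)$ and $(P_i')$ be families of walks in $B(x,Cw)$, where $P_i$ and $P'_i$ have
the same ends, of total lengths $m,m'\le Cw$. Define $\phi'$ by
$\nabla\phi'=\nabla\phi-\sum P_i+\sum P'_i$. Suppose that $b\ge0$ and
$|\nabla\phi-\sum P_i|+\max(m,m')\le|\nabla\phi|+b$ for all $\phi$ in a set $E$. Then
\begin{equation}\label{eq:L1}
\sum_{\phi\in E}\pi(\phi)|f(\phi)-f(\phi')|\lesssim\big(\nu(E)e^{\beta b}\calE_x\big)^{1/2}+e^{\beta b}\calE_x .
\end{equation}
If moreover $|\nabla\phi'|\le|\nabla\phi|-s$ on $E$, and $E'$ is the image of $E$, then
\begin{equation}\label{eq:gain}
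\nu(E)\lesssim e^{-\beta s}\nu(E')+e^{\beta b}\calE_x .
\end{equation}
\end{lemma}

\begin{proof}
Erase backtracks, commute adjacent letters, and replace two adjacent letters at an angle of at least
$120^\circ$ by their sum, which is a letter or zero. These operations never increase the length, and they
reduce any word to a sorted word in two neighbouring letters, determined by its displacement. Each of them is
realised by $O(1)$ single-site moves, and the parity of the ends costs $O(1)$ edges.

Reduce the $P_i$ one at a time, and then undo the reductions of the $P'_i$. This leads from $\phi$ to $\phi'$
in $O(w^2)$ moves which do not depend on $\phi$. Along the way the mass is at most $|\nabla\phi|+b+C$, and the
potential changes by $O(hw^2)$. By Cauchy--Schwarz,
$\sum_E\pi(\phi)(g(\phi)-g(\phi'))^2\lesssim e^{\beta b}\calE_x$. Now use
$|g^2-g'^2|\le2g|g-g'|+(g-g')^2$ and $g^2\le2g'^2+2(g-g')^2$.
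\end{proof}

A trail is \emph{straight} if its excess is at most $\delta$ times its length. A vertex is \emph{crooked} if
it is the start of a trail with length in $[w,10r_0]$ which is not straight. A \emph{neck} of width $d\le w$
at $x$ consists of two walks $P,Q$ of total length $m\le1000w$ with $|\nabla\phi-P-Q|=|\nabla\phi|-m$, such
that $P$ ends at $x$, $Q$ starts at distance $d$ from $x$, and the start of $P$ is within distance $m-2w$ of
the end of $Q$. For $x\in\Lambda^L$,
\begin{equation}\label{eq:defects}
\nu(x\text{ is crooked})\lesssim\ngl+e^{Cw}\calE_x,\qquad
\nu(\text{neck of width $d$ at }x)\lesssim\ngl+e^{Cw+2\beta d}\calE_x .
\end{equation}
For the first bound, replace the trail by a geodesic, apply \eqref{eq:gain} with $b=0$, and sum over the
$e^{Cw}$ possible trails. For the second, do the same with the walk formed by $P$, a geodesic of length $d$,
and $Q$. Now $b=2d$ and $s=w$.

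\section{Mobility of steps}\label{sec:mobility}

The aim of this section is to show that certain shapes of a step are unlikely when $\calE$ is small. An
\emph{arc} is a subpath of a step. An arc of level $k$ is \emph{$r$-free} if, within distance $r$ of it on the
cover, all sites are bulk sites and all steps have level $k$. It is \emph{free} if it is $400w$-free. It is
\emph{driven} if $U\ge k$ within distance $400w$. A \emph{lid} for an arc is a polygonal path which closes it
to a Jordan curve in the plane, with interior on the low side of the arc.

\begin{definition}\label{def:unstable}
A free arc of length $n\ge w$ is \emph{unstable} in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item $n\le\ell$ and its excess is at least $\kappa n$.
\item It is driven, $n\le100K\ell$, and its chord is at least $K\ell$.
\item It is driven, $n\le100K\ell$, and it has a lid of $\|\cdot\|$-length at most $(1-\kappa)n$.
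\item $n\le\ell$, and every subarc of length at least $w$ has chord at least half its length. Moreover, a
vertex $z$ splits the arc into parts of lengths $w\le n_1\le n_2$, with other ends $p_1,p_2$, such that
$|p_1|\le n_1/\kappa$ and, for some $\lambda$, $\lambda(z)-\lambda(p_i)\ge\kappa n_i$ for $i=1,2$.
\end{enumerate}
\end{definition}

We call an arc of type (d) a \emph{hook}. Excluding hooks will prevent a step from winding slowly around $o$
over many scales.

\begin{theorem}\label{thm:mobility}
For all $U,\tau$ and every probability measure $\nu=f\pi_U^\tau$ with $\nu(\calN)<\infty$,
\[
\nu(\Lambda^{2L}\text{ contains an unstable arc})\lesssim\sqrt{\nu(\calN)\,\calE}+h^{-1/2}\calE+\ngl .
\]
\end{theorem}

The proof occupies the rest of the section. We write $W(\Gamma)$ for the $\pi$-probability of the skeleton
$\Gamma$, and $F(\Gamma)=\pi(f\mid\Gamma)$.

\subsection{Pushing an arc}
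An arc of $\Gamma$ is \emph{regular} if it is $300w$-free, no vertex within distance $300w$ is crooked for
$\Gamma$, and
\begin{equation}\label{eq:regular}
\sum_{x,d}e^{-2\beta d}\,\mathbf 1\{\Gamma\text{ has a neck of width $d$ at }x\}\le h^{1/4},
\end{equation}
the sum being over $x$ within distance $w$ of the arc. Two vertices of steps are \emph{remote} if no arc of
length at most $3w$ joins them.

\begin{lemma}\label{lem:neck}
For a regular arc, $\sum e^{-2(\beta-C)d(v,v')}\le h^{1/10}$, where $v$ runs over the arc and $v'$ over the
vertices of steps which are remote from $v$.
\end{lemma}

\begin{proof}
Pairs with $d(v,v')>w$ make a negligible contribution. For any other pair we find a neck of width at most
$d(v,v')$ within distance $w$ of $v$. The lemma then follows from \eqref{eq:regular}.

In $B(v,50w)$ the steps form disjoint cross-cuts of one level, each of length at most $200w$, since trails are
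straight. For the same reason $v$ and $v'$ lie on different cross-cuts. Take two distinct cross-cuts which are
met consecutively by a geodesic from $v$ to $v'$. They border a common region, so their entry and exit points
alternate on the circle. Some entry point and some exit point are thus at most $90^\circ$ apart. By
\eqref{eq:norm} their graph distance is at most $95w$, while the two pieces joining them to the geodesic
have total length at least $110w$. These pieces belong to different cross-cuts, by straightness, and they
form a neck.
\end{proof}

An arc of length $m\le w$ is \emph{crumpled} if its chord is at most $m/2$. An edge is \emph{good} if it lies
in no crumpled arc, and a letter is good if it contains a good edge. Any family of intervals has a disjoint
subfamily covering half of its union. On a regular arc this has two consequences. In a subarc of length
$m\ge w$, at most $C\delta m$ edges are not good. And if two consecutive good letters are $m$ edges apart, then
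$m\le C\delta w$ and the arc between them has excess at least $m/4-C$.

Let $a_i,a_j$, with $i<j$, be good letters of a regular arc, and let $e$ be any letter. The \emph{push}
$(i,j,e)$ translates the part strictly between them by $e$, replaces $a_i$ and $a_j$ by geodesics with
displacements $a_i+e$ and $a_j-e$, and erases the loops so created. By Lemma~\ref{lem:neck}, remote vertices
are far apart. If an arc of length $m\le3w$ contains a good letter, its chord is at least $m/2$. So
intersections occur only within $O(1)$ edges of the two junctions. The result is a skeleton $\Gamma'$, and
$\Gamma$ can be recovered from $\Gamma'$, the two positions and a bounded amount of further information.

\begin{lemma}\label{lem:weights}
For a push on a regular arc of length at most $200K\ell$,
\[
\big|\log\big(W(\Gamma')/W(\Gamma)\big)+H_U(\Gamma')-H_U(\Gamma)\big|\le1 .
\]
\end{lemma}

\begin{proof}
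Put $v_y=h(|\Gamma(y)+\omega(y)-U(y)|-|\Gamma(y)-U(y)|)$ and
$Z_t(\Gamma)=\sum_\omega\exp(-\beta|\nabla\omega|-t\sum_yv_y)$. Then $W(\Gamma)$ is proportional to
$e^{-H_U(\Gamma)}Z_1(\Gamma)$.

For $t=0$ we have a polymer gas. A polymer is a short loop $\gamma$ with a multiplicity $n$, its weight is
$e^{-\beta n|\gamma|}$, and incompatible polymers share a vertex. By the Koteck\'y--Preiss theorem \cite{KP},
$\log Z_0(\Gamma)=\sum\Phi(\mathcal K)$, summed over connected families $\mathcal K$ of polymers all compatible
with $\Gamma$. The function $\Phi$ is translation invariant, and
$\sum_{\mathcal K\ni v}|\Phi(\mathcal K)|e^{(\beta-C)|\mathcal K|}\le1$ for each vertex $v$, where
$|\mathcal K|$ is the total length.

Compare the families excluded by $\Gamma$ and by $\Gamma'$. Those touching only the translated part are
matched by translation, and those touching only the rest are matched with themselves. A family left over comes
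within $O(1)$ of a vertex $v$ of the translated part, and of a vertex $v'$ of the rest or outside the bulk.
Being made of closed loops, it has length at least $2d(v,v')-C$. Remote pairs and non-bulk vertices contribute
$o(1)$ as $h\to0$, by Lemma~\ref{lem:neck} and freeness. There are at most $C(1+d)^2$ other pairs at distance
$d$, because the junctions are good. Hence $|\log Z_0(\Gamma')-\log Z_0(\Gamma)|\le Ce^{-\beta/2}$.

Next, $\partial_t\log Z_t(\Gamma)=-\sum_y\bbE_{t,\Gamma}[v_y]$. Let $X$ be the set of sites within distance
$C$ of the arc, and take independent samples $\omega,\omega'$ for $\Gamma,\Gamma'$. Exchange them on the blob
of $y$ whenever this blob avoids $X$. With \eqref{eq:peierls} and Cauchy--Schwarz this gives
\[
|\bbE_{t,\Gamma}[v_y]-\bbE_{t,\Gamma'}[v_y]|\le h\,\bbE\big[|\omega(y)|+|\omega'(y)|;\ \text{the blob of $y$ meets }X\big]
\le Che^{-\beta-\operatorname{dist}(y,X)} .
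\]
The sum over $y$ is at most $Che^{-\beta}|X|\le C\beta e^{-\beta}$.
\end{proof}

\subsection{From skeletons to configurations}
A pair of skeletons $(\Gamma,\Gamma')$ is \emph{elementary} if $\Gamma'$ is obtained by replacing an arc
$P\subset\Lambda^{L}$ of length $m\le w$ by an arc $P'$, and the following hold. The excess of $P$ is at least
$m/4-C$, and $||P'|-m|\le C$. The skeletons agree at distance more than $C$ from $P$. They contain a trail of
length $w$ at distance between $20w$ and $100w$ from $P$.

\begin{lemma}\label{lem:transfer}
Summing over elementary pairs,
\[
\sum\min(W(\Gamma),W(\Gamma'))\,|F(\Gamma)-F(\Gamma')|\lesssim\sqrt{\nu(\calN)\,\calE}+e^{Cw}\calE+\ngl .
\]
\end{lemma}

\begin{proof}
Fix $P,P'$ with first vertex $x$. There are $C^m$ choices for given $x$ and $m$. Let $N_x$ be the event that a
trail of length $w$ starts in $B(x,200w)$, so that $\sum_x\nu(N_x)\lesssim\nu(\calN)$. Let $X$ be the set of
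sites within distance $C$ of $P$, and let $O$ be the event that no short loop meets or encloses a site of $X$.
Conditioning one site at a time, \eqref{eq:peierls} gives $\pi(O\mid\Gamma)\ge C^{-m}$. Given $O$, the law of
$\omega$ is the same for $\Gamma$ and $\Gamma'$. With $F_O(\Gamma)=\pi(f\mid\Gamma,O)$, it suffices to treat
$|F_O(\Gamma)-F_O(\Gamma')|$ and, by symmetry, $|F(\Gamma)-F_O(\Gamma)|$.

For the latter, take independent samples $\omega,\omega'$ given $\Gamma$. Let $\tilde\omega$ be the first
sample after an exchange on all blobs meeting $X$. The exchange preserves the product measure, and
$\tilde\omega\in O$ exactly when $\omega'\in O$. Hence
\[
\pi(O\mid\Gamma)\big(F(\Gamma)-F_O(\Gamma)\big)=\bbE\big[f(\Gamma+\omega)-f(\Gamma+\tilde\omega);\ \omega'\in O\big].
\]
Let $G$ be the event, invariant under the exchange, that all clusters meeting $B(x,10w)$ have total length at
most $w$. If $G$ fails, then near $x$ there is a loop longer than $4w$, or a connected family of loops with
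total length in $[w,5w]$. A loop of $\omega$ longer than $4w$ contains a crooked vertex. For a family, use
\eqref{eq:peierls} for its loops in $\omega'$, and \eqref{eq:gain} to erase its loops in $\omega$. After
multiplying by $W(\Gamma)$ and summing over $\Gamma$, the contribution of $G^c$ is therefore
$\lesssim\ngl+e^{Cw}\calE_x$.

On $G$, perform the exchange one cluster at a time, in a fixed order. All these clusters lie in $B(x,4w)$, so
the weight of the pair changes by a factor $\exp(O(hw^5))\le2$. The original pair is determined by the current
pair and the current cluster. It thus suffices to estimate the exchange of a single cluster, made of loops
$\mathcal K_1$ of the first sample and $\mathcal K_2$ of the second, with lengths $k_1+k_2=k\le w$. There are
at most $Cw^2C^k$ such patterns.

Let $E$ be the set of $\phi$ which contain $\mathcal K_1$ and whose skeleton forms an elementary pair by
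means of $P,P'$. Straightening $P$, or erasing $\mathcal K_1$, leaves the distant trail intact. So
\eqref{eq:gain} gives
\[
\nu(E)\lesssim e^{-\beta\max(m/4,\,k_1)}\nu(N_x)+\calE_x .
\]
The second sample contains $\mathcal K_2$ with probability at most $e^{-(\beta-1)k_2}$. By \eqref{eq:L1} with
$b=k_2$, the contribution of the pattern, summed over $\Gamma$, is
\[
\lesssim C^{m+k}\Big(e^{-\beta(m+k)/10}\sqrt{\nu(N_x)\calE_x}+\calE_x\Big).
\]
The same bound with $k=0$ holds for $\sum_\Gamma W(\Gamma)|F_O(\Gamma)-F_O(\Gamma')|$, by \eqref{eq:L1}
applied to the replacement of $P$ by $P'$. Sum over the patterns, over $P,P'$, and finally over $x$ using
Cauchy--Schwarz.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mobility}}
For types (a)--(c) put $n_1=n_2=n$, and let $p_1$ be the first end of the arc.

\smallskip\noindent\emph{Step 1: many pushes lower the energy.}
We claim that an unstable arc has at least $c_\kappa n_1n_2$ pairs of letters, one of them within $n_1$ edges of
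$p_1$, with the following property. For a suitable $e$, the push lowers $H_U$ by at least $3\beta/2$, provided
that it is defined. Note that if $\lambda(a_i)=1$ and $\lambda(a_j)=-1$, then $a_i+a_j$ is a letter or zero. The
push with $e=-a_i$ then removes at least two edges.

In cases (a) and (d) there are $c_\kappa n_1n_2$ such pairs, by \eqref{eq:excess} and by the definition of a
hook respectively. The potential changes by $O(h\ell)$, which is at most $\beta/4$ if $c_0$ is small.

On a driven arc, the decrease of the potential is $h$ times the net number of sites raised. Up to $O(1)$ this
number is a fixed multiple of $\det(e,z_j-z_i)$, where $z_i,z_j$ are the positions of the letters. In case (b),
take $i$ and $j$ within $\ell$ edges of the two ends, and $e$ transversal to the chord. For large $K$ the
potential decreases by at least $6\beta$, while at most four edges are added.

In case (c), for each pair $\pm\lambda$ draw the lines $\{\lambda=\text{const}\}$ which bisect the edges
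perpendicular to them. A letter crosses one of these lines exactly when $\lambda\neq0$ on it. In total the arc has
$n+O(1)$ crossings and the lid at most $(1-\kappa)n+O(1)$; we may replace the lid by a shortest path in the
closed domain when counting. So for some $\lambda$, the domain contains $c\kappa n$ segments of these lines
with both ends on the arc. Such a segment joins letters $i<j$ with $\lambda(a_i)=-\lambda(a_j)$. Together with
the arc between them it bounds a part of the domain, lying on the side to which $a_i$ points. The push with
$e=-a_i$ decreases the signed area of this low part, so it does not increase the potential by more than $O(h)$.

Now cut the arc into $100K$ blocks of equal length. Discard a segment if the block of one of its two letters
contains fewer than $c'\kappa n$ letters with the same value of $\lambda$. If $c'$ is small, some segment
remains. Moving $i$ and $j$ within their blocks, among letters with the same value of $\lambda$, alters the
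change of potential by $O(h\ell)\le\beta/4$. This proves the claim.

\smallskip\noindent\emph{Step 2: marked arcs.}
There are $\lesssim1$ choices for the type and for the dyadic ranges of $n_1,n_2$. Fix them, and let $n_1,n_2$
now denote the dyadic values. A \emph{marked arc} is a skeleton with an arc, one end of which is
distinguished. Let $\calC_0$ consist of the marked arcs obtained from unstable ones in $\Lambda^{2L}$ by
deleting at most $\delta n_1$ edges at $p_1$, which is the distinguished end, and at most $\delta n_2$ at
the other end.

A push of a regular marked arc is \emph{admissible} if it lowers $H_U$ by at least $\beta$, its letters are at
least $C$ edges from the ends, and one of them is within $3n_1$ edges of the distinguished end. It does not
move the ends. Let $\calC_{j+1}$ consist of $\calC_j$ and the results of admissible pushes of its regular
members. Put
\[
\mathsf a_j=\frac1{n_1n_2}\sum_{\calC_j}W(\Gamma)F(\Gamma).
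\]
The probability to be estimated is at most $C\delta^{-2}\mathsf a_0$, and trivially $\mathsf a_j\le h^{-C}$.

Let $j\le\delta w$. A member of $\calC_j$ differs from one of $\calC_0$ in $C\delta w$ edges and by
displacements of at most $C\delta w$. It is therefore $300w$-free. If it is regular, it has at least
$c_\kappa n_1n_2$ admissible pushes. Indeed, at most $C\delta n_1n_2$ of the pairs from Step~1 have been
destroyed or involve a letter which is not good, and the changes of potential move by $O(hw)$.

We also have the following counting property. Given a skeleton and a vertex, the arcs of $\calC_j$ through that
vertex have at most $C_\kappa n_1$ possible distinguished ends and $Cn_2$ other ends. This needs proof only
for hooks. There the distinguished end lies in $B(3n_1/\kappa)$, and the arc stays outside this disc after its
first $C_\kappa n_1$ edges. Apply this to the farthest possible end on either side of the vertex. The same count
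applies to arcs obtained from members of $\calC_j$ by any one further push.

\smallskip\noindent\emph{Step 3: a recursion.}
By the counting property, \eqref{eq:defects} and Markov's inequality for \eqref{eq:regular}, the arcs which are
not regular contribute $\lesssim h^{-1/2}\calE+\ngl$ to $\mathsf a_j$.

For an admissible push $(i,i',e)$ with result $\Gamma'$, let
$\Gamma=\Gamma_0,\Gamma_1,\dots,\Gamma_r=\Gamma'$ be the results of the pushes $(i,i'',e)$ as $i''$ runs
through the good letters from $i$ to $i'$. Consecutive terms form elementary pairs. By
Lemma~\ref{lem:weights}, $W(\Gamma)\le e^{1-\beta}W(\Gamma')$ and $W(\Gamma)\le e^{C\beta}W(\Gamma_k)$ for all
$k$. Therefore
\[
W(\Gamma)F(\Gamma)\le e^{1-\beta}W(\Gamma')F(\Gamma')
+e^{C\beta}\sum_k\min(W(\Gamma_k),W(\Gamma_{k+1}))|F(\Gamma_k)-F(\Gamma_{k+1})| .
\]
Average over the admissible pushes and sum over the regular members of $\calC_j$. Each member of $\calC_{j+1}$
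arises at most $Cn_1n_2$ times. Each elementary pair arises at most $C_\kappa w(n_1n_2)^2$ times: it determines
the moving junction up to $Cw$ choices, after which there are $C_\kappa n_1n_2$ choices for the ends and
$Cn_1n_2$ for $i,i'$. By Lemma~\ref{lem:transfer},
\[
\mathsf a_j\le e^{-\beta/2}\mathsf a_{j+1}+q^C\big(\sqrt{\nu(\calN)\calE}+h^{-1/2}\calE+\ngl\big).
\]
Iterate this $\fl{\delta w}$ times, and note that $e^{-\beta\fl{\delta w}/2}h^{-C}$ is negligible. \qed

\section{Some equilibrium estimates}\label{sec:eq}

Here we show that under a pinned measure the steps follow those of $U$. Put $R=qD\rho$. A \emph{profile} is
either $\theta/2\pi$ or a function $u_s=u_0+s\chi$. Here $s\in\frac16\bbZ\cap[0,7D]$, and $\chi$ takes values in
$[0,1]$, is $1/R$-Lipschitz, and is identically $0$ or identically $1$ on $B(\rho)$. In $B(\rho)$, a profile is an
integer exactly on a ray in the direction of a letter, which we call \emph{the ray}. Let $\alpha=65/360$.

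\begin{proposition}\label{prp:eq}
Let $u$ be a profile, $U=\fl u$, and let $\tau$ be arbitrary. Typically under $\pi_U^\tau$,
\begin{equation}\label{eq:sandwich}
\fl{u-\alpha}\le\Gamma\le\fl{u+\alpha}\quad\text{on }\Lambda^{5L}\setminus B(r_0),
\end{equation}
and $|\Gamma-U|,|\phi-U|\le D/2$ on $\Lambda^{6L}$. If $\tau=U$, then typically $|\phi-U|\le D$ everywhere.
\end{proposition}

We first record two deterministic facts, which are used again in the next section.

\begin{lemma}\label{lem:sup}
If \eqref{eq:sandwich} holds and $\Lambda^{2L}$ has no crooked vertex, then $|\Gamma-U|,|\phi-U|\le Cw^3$ on
$\Lambda^{6L}$.
\end{lemma}

\begin{proof}
The short loops through an edge concatenate to a closed trail of diameter at most $2w$, which must be shorter
than $w$. Hence $|\omega(y)|\le Cw^2$. Outside $B(r_0)$, $\nabla\Gamma$ is bounded. So inside $B(2r_0)$ it splits
into $O(r_0)$ open trails and at most one closed trail per connected component. Each of these $O(r_0^2)$ trails
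is shorter than $10r_0$.
\end{proof}

\begin{lemma}\label{lem:hook}
Consider an arc whose subarcs of length at least $w$ have chord at least half their length. Suppose that each
end $p$ is within distance $r_1+|p|/10+C$ of the ray, and that the arc has a vertex $z$ with $|z|\ge r_0/10$, at an
angle between $64^\circ$ and $180^\circ$ from the ray. Then there is a $\lambda$, negative on the ray, with the
following property. For either end $p$, both $\lambda(z)-\lambda(p)$ and the length of the part from $z$ to
$p$ are comparable to $|z|+|p|$. In particular, if the arc is free and no longer than $\ell$, it is a hook.
\end{lemma}

\begin{proof}
Take the $\lambda$ which vanishes at $60^\circ$ from the ray, on the side of $z$. Then $\lambda(z)\ge c|z|$ and
$\lambda(p)\le-c|p|+2r_1$, and $r_0/10=10^4r_1$ is large enough to absorb the last term. Finally
$c(\lambda(z)-\lambda(p))\le\text{length}\le C(|z|+|p|)$.
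\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:eq}]
\emph{Step 1: away from the core.} Let $V$ be $\fl u$ or $\fl{u+1/2}$, and let $x\in\Lambda^{2L}$. Suppose that
in $B(x,2L)$ the function $V$ jumps at most along a ray from $o$ in the direction of a letter. We claim that
typically $\Gamma(x)\le V(x)$, provided that $x$ is at distance at least $\ell_1=C_1\beta/(Ah)$ from the jumps,
for a large constant $C_1$.

Let $\mathcal H$ be the union of $\{\phi>V\}$ with the clusters of $\{\phi\le V\}$ of diameter at most $w$. If
$\Gamma(x)>V(x)$, then $x$ lies in a component of $\mathcal H$ of diameter greater than $w$. For
$\beta/h\le r\le L$, let $S_r$ be the component of $x$ in $\mathcal H\cap B(x,r)$. Let $a_r$ be its number of sites and
$p_r\ge w$ its perimeter. Let $m_r$ count its boundary edges with another site of $\mathcal H$ on the
outside, and $b_r$ those across which $V$ jumps. The jumps form a geodesic in the direction of a letter. So
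$p_r\ge2b_r$, and $p_r-2b_r\ge c\ell_1$ if $b_r>0$.

Fix a possible value $S$ of $S_r$, together with the edges counted by $m_r$, and lower $\phi$ by one on $S$. The
mass decreases by at least $p-2m-2b$. Since $V\ge U$, the potential decreases by at least $h(a-2N)$, where $N$
counts the sites of $S$ which are now below $V$. Apart from $Cwp$ sites near the jumps, these sites are enclosed
by short loops. By \eqref{eq:peierls}, the number $N'$ of sites of $S$ enclosed by short loops satisfies
\[
\log\pi(e^{2hN'})\le\sum_\gamma\big(e^{2h|S\cap\operatorname{int}\gamma|}-1\big)e^{-(\beta-1)|\gamma|}\le ha/2 .
\]
So the probability of $S$ is at most $\exp(-\beta(p-2m-2b)-ha/2+Chwp)$. Each hole of $S$ has perimeter at least $w$,
and at most $h^{-3}$ possible locations. Hence there are at most $e^{\eta\beta p}$ choices of perimeter $p$, where
$\eta=C/A$. A union bound shows that typically, for all integers $r$ in the above range,
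\begin{equation}\label{eq:degiorgi}
\tfrac12(p_r-2b_r)+\frac{h\,a_r}{2\beta}\le2m_r+4\eta b_r+\frac w{10}.
\end{equation}

We have $m_r\le6(a_{r+2}-a_r)$ and $b_r\le Cr$. For large $C'$, it follows that the quantity
$a_r-C'\eta\frac\beta h(r+100\frac\beta h)$, once positive, grows by a factor $1+h/(24\beta)$ whenever $r$
increases by two. As $a_r\le CL^2$, this forces $a_r\le C\eta(\beta/h)^2$ for $r\le3\beta/h$. So
$m_r\le C\eta\beta/h$ for some $r\in[\beta/h,2\beta/h]$. For this $r$, \eqref{eq:degiorgi} gives first $b_r=0$, by
the choice of $C_1$, and then $p_r\le C\eta\beta/h$. Thus $S_r$ does not reach the circle, $m_r=0$, and
$p_r\le w/5$. This contradiction proves the claim.

The symmetric lower bound holds with $\fl u$ and $\fl{u-1/2}$. At each $x$, one of $u$ and $u+1/2$ has integer
part $\fl{u+\alpha}$ and is at distance at least $\alpha$ from $\bbZ$. This proves \eqref{eq:sandwich} for
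$|x|\ge C\ell_1$. It remains to treat $|x|<C\ell_1$, and we may assume that $o\in\Lambda^{4L}$. The claim also
shows that in $B(L)$ we typically have $\Gamma=U$ at distance more than $\ell_1$ from the ray.

\smallskip\noindent\emph{Step 2: the core.} Let $\ell_0=\delta^2\beta/h$, which is much larger than $\ell_1$ and
smaller than $\ell$. Replacing a trail of length $n\le\ell_0$ by a geodesic changes the potential by at most
$Chn^2\le\delta\beta n/2$. So typically all trails in $B(L)$ with length in $[w,\ell_0]$ are straight.

From a vertex $z$ of a step, with $r_1/2\le|z|\le\ell_0/100$, follow the step in both directions for $\ell_0/2$
edges or until $o$. By straightness, the two directions cannot both reach $o$. Nor can they both avoid it: the two
ends would then be near the ray and at almost the same distance from $o$, hence within $\ell_0/10$ of each other.
For the same reason, the strands joining $o$ to such vertices cannot include both an incoming and an outgoing one.
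Since the flux at $o$ is one, there is exactly one such strand.

Its part between the radii $r_1$ and $\ell_0/200$ is free. By Theorem~\ref{thm:mobility} with $f=1$ and
Lemma~\ref{lem:hook}, typically this part stays within $64^\circ$ of the ray outside $B(r_0/10)$. As $\Gamma=U$ on
both sides of the strand at radius $\ell_0/400$, away from the ray, \eqref{eq:sandwich} follows.

The bounds on $\Lambda^{6L}$ follow from Lemma~\ref{lem:sup} and \eqref{eq:defects}. For the last assertion, apply
them in a disc whose radius is larger by $10L$. In $\Lambda$ this larger measure has boundary values typically
within $D/2$ of $U$. By monotonicity it then lies between the translates of $\pi_U$ by $\pm\fl{D/2}$.
\end{proof}

\section{The lower bound}\label{sec:lower}

The goal of this section is to prove Proposition~\ref{prp:lower} at a given site $x_0$. If $|x_0|\ge4R$, let
$\chi$ be $1$ on $B(x_0,R)$ and $0$ outside $B(x_0,2R)$, and let $\Lambda=B(x_0,3R)$. Otherwise let $\chi$ be $1$
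on $B(5R)$ and $0$ outside $B(6R)$, and let $\Lambda=B(7R)$. Write $U_s=\fl{u_s}$.

\subsection{Turning the spiral by $60^\circ$}
The following lemma is deterministic. Driven arcs are defined with respect to $U_s$.

\begin{lemma}\label{lem:turn}
Suppose that $\fl{u_{s-1/6}-\alpha}\le\Gamma\le\fl{u_s+\alpha}$ on $\Lambda^{5L}\setminus B(r_0)$, and that
$\Lambda^{2L}$ contains no crooked vertex and no unstable arc. Then $\Gamma\ge\fl{u_s-\alpha}$ on
$\Lambda^{5L}\setminus B(r_0)$.
\end{lemma}

\begin{proof}
Write $u=u_s$ and measure it in degrees, so that $\alpha=65^\circ$. We work on the cover with the steps of level
$0$, of which all other steps are copies. Outside $B(r_0)$ they lie in $\{-66^\circ\le u\le126^\circ\}$. If the
lemma fails, there is a site $z\notin B(r_0)$ with $65^\circ\le u(z)\le125^\circ$ and $\Gamma(z)<0$. Necessarily
$\chi(z)>0$, so $z$ is far from the boundary. Everything below takes place within distance $C\rho$ of $z$.

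\smallskip\noindent\emph{Step 1: the steps are free.} We claim that outside $B(r_1/2)$ the steps lie in
$\{-130^\circ\le u\le190^\circ\}$. Suppose that a step has a vertex in $B(r_0)\setminus B(r_1/2)$ with
$u>190^\circ$; the other case is symmetric. By straightness, in each direction it leaves $B(r_0)$ or reaches $o$,
within $10r_0$ edges in total. Also, one of the two directions avoids $B(r_1/20)$. So there is a point
$y\notin B(r_1/20)$ of the step with $u(y)=190^\circ$, from which both directions reach
$\{u=126^\circ\}\cup\{o\}$. Apply \eqref{eq:excess} with the $\lambda$ which vanishes at $180^\circ$. This trail
has excess at least $cr_1>10\delta r_0$, a contradiction. The range of $u$ on the steps is thus at most
$320^\circ$, and all arcs outside $B(r_1)$ are free.

\smallskip\noindent\emph{Step 2: excursions are small.} An \emph{excursion} is a maximal piece of a step of level
$0$ on which $u>0$ and the distance to $\{u=0\}\cup\{o\}$ exceeds $r_1$. Its arcs are free and driven.

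Suppose that an arc of an excursion has a lid of at most three segments, enclosing a domain of diameter at most
$4K\ell$. Then its length is at most $100K\ell$. To see this we cut the polygon as in \cite{Chazelle}. Triangulate
it, start from the middle segment of the lid, and repeatedly pass to the sub-polygon with more edges of the arc.
Stop when at most $100K\ell$ edges remain. If the arc was longer, at least $50K\ell$ remain. The new lid has norm
at most $16K\ell$, so we have found an unstable arc of type (c).

It follows that every excursion has diameter less than $K\ell$. Otherwise take a minimal piece whose ends are at
Euclidean distance $K\ell$. It is a cross-cut of a $K\ell\times2K\ell$ rectangle, whose boundary provides a lid.
So its length is at most $100K\ell$, and it is unstable of type (b).

\smallskip\noindent\emph{Step 3: an excursion enclosing $z$.} Join $z$ to a point with $u=137^\circ$ outside
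$B(\rho/2)$, by a path in $\{65^\circ\le u\le137^\circ\}\setminus B(r_0)$. An excursion meeting this path is
either closed, or lies within $C\ell$ of $o$ and has both ends at distance $r_1$ from the ray. In the second case
close it by a segment. This segment lies in the $r_1$-neighbourhood of the ray, which is convex, so it meets
neither the path nor the interior of the excursion. None of these Jordan curves encloses the far end of the path,
where $\Gamma\ge0$. Counting signed crossings, one of them encloses $z$ and has its interior on the low side.

By Step~2 its length $n$ is at most $100K\ell$. It is not of type (c), so it is not closed and its excess is at
most $\kappa n+C$. Together with the absence of arcs of type (a), this shows that its subarcs of length at least
$w$ have chord at least half their length. It meets the radial half-line from $z$, near a vertex $z'$ to which
Lemma~\ref{lem:hook} applies. If $n\le\ell$ it is a hook, a contradiction.

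Let $n>\ell$. By \eqref{eq:excess} and Lemma~\ref{lem:hook}, the shorter of the two parts has length at most
$C\kappa n<\ell/2$, and its end is within $C\kappa n$ of $o$. So the excursion advances by $(1-C\kappa)n$, in norm,
along the ray. Read from that end, all but $C\kappa n$ of its letters point along the ray, and these have
$\lambda=-1$. Keeping only $\ell/2$ edges of the longer part, we again obtain a hook.
\end{proof}

\begin{proposition}\label{prp:block}
Start from $\pi_{U_0}$ in $\Lambda$, and run the dynamics of $\pi_{U_s}$ for a time $T_1$, successively for
$s=\frac16,\frac26,\dots,7D$. For some $T_1$ with $h^{-2}\le T_1\lesssim h^{-2}$, the final configuration is at least
$U_{7D}-D$ on $\{\chi>0\}$ with probability at least $1/2$.
\end{proposition}

\begin{proof}
At each change of $s$ the density is multiplied by $\pi_{U_{s-1/6}}/\pi_{U_s}$, which is decreasing and at most
$e^{2h|\Lambda|}$. So the density $f$ with respect to the current measure is always decreasing, and
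$\log\sup f\lesssim1/h$. Lemma~\ref{lem:mass} and Jensen's inequality give $\nu_t(\calN)\lesssim1/h$. By
\eqref{eq:entropy}, each stage contains a time $t_s$ at which $\calE\lesssim1/(hT_1)$.

Take $T_1=q^Ch^{-2}$ with $C$ large. By Theorem~\ref{thm:mobility} and \eqref{eq:defects}, the probability that
$\Lambda^{2L}$ has a crooked vertex or an unstable arc at time $t_s$ is at most $q^{-5}$. The upper bound in
\eqref{eq:sandwich} is a decreasing event. It is typical at time $t_s$, because the law lies below $\pi_{U_s}$.

Let $A_s$ be the lower bound in \eqref{eq:sandwich} for $u_s$. This event is increasing, so its probability
increases with time. Lemma~\ref{lem:turn} now gives
\[
\nu_{t_s}(A_s^c)\le\nu_{t_{s-1/6}}(A_{s-1/6}^c)+2q^{-5}.
\]
The event $A_0$ is typical at time $t_0=0$, and there are $42D$ stages. Apply Lemma~\ref{lem:sup} at time
$t_{7D}$, and use monotonicity in time once more.
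\end{proof}

\subsection{Proof of Proposition~\ref{prp:lower}}
We need a stability statement. Let $u$ be a profile and $h^{-4}\le r\le2h^{-4}$. If $\phi_0\ge\fl u$ on
$B(x_0,r)$, then typically
\begin{equation}\label{eq:stable}
\phi_t\ge\fl u-2D\quad\text{on }B(x_0,r/2)\text{ for all }t\le h^{-3}.
\end{equation}
Indeed, consider the stationary dynamics of $\pi_{\fl u-D}$ in $B(x_0,r)$. By Proposition~\ref{prp:eq} and a
union bound over its jumps, it typically stays between $\fl u-2D$ and $\fl u$. Its order with $\phi_t$ can only
be violated through a chain of successive clock rings at neighbouring sites which starts at the boundary.
Typically no such chain covers the distance $r/2$ in time $h^{-3}$.

Now make $\lceil q^2\rceil$ successive attempts. In each, run the process of Proposition~\ref{prp:block}, lowered
by $3D$, with the clocks of $\phi_t$ and an independent initial condition. Let $T$ be the total time. By
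\eqref{eq:stable} with $r=2h^{-4}$ and Proposition~\ref{prp:eq}, typically every attempt lies below $\phi_t$. The
attempts are independent, so typically one of them succeeds. When it ends, $\phi_t\ge U_{7D}-4D$ on
$B(x_0,h^{-4})$. Applying \eqref{eq:stable} from that time with the profile $u_{7D}$, we typically have
$\phi_T(x_0)\ge U_{7D}(x_0)-6D=U_0(x_0)+D$. \qed

\section{The upper bound}\label{sec:upper}

In this section we prove Proposition~\ref{prp:upper}. Let $U=\fl{\theta/2\pi}$, and suppress all moves which
would take the height above $U+10D$. By the bound on chains of clock rings and a union bound over a disc of radius
$h^{-4}$, it suffices to show that a given site $x$ typically does not reach this ceiling before time $T'$.

Let $\Lambda=B(x,20L)$ and $\pi=\pi_{U+10D}$. Let $\psi_t$ be the dynamics of $\pi$, started from
$\pi_{U+2D}^{U+10D}$. By Proposition~\ref{prp:eq} and monotonicity, typically $\psi_0\ge U$. In that case
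$\psi_t$ stays above the process with a ceiling, since the two Hamiltonians have the same increments below the
ceiling. The density of $\psi_t$ is decreasing, and initially it is at most $e^B$ with
$B=16Dh|\Lambda|\lesssim1/h$. The clocks at $x$ are silent for a unit of time with probability $e^{-2}$. So it
suffices to show, for each fixed $t\le T'+1$, that typically $\psi_t(x)<U(x)+10D$.

\subsection{The steps sweep a small area}
Let $\Theta$ be the number of sites of $B(x,3/h)$ at which $\Gamma>U+3D$. By Proposition~\ref{prp:eq}, typically
$\Theta=0$ initially. One move changes $\Theta$ by at most $Cw^2$. It can change $\Theta$ only if it takes place
within distance $Cw$ of $o$ or of a component counted by $\calN$.

For the stationary dynamics of $\pi$ we use the decomposition of Lyons and Zheng \cite{LZ}. It reads
$\Theta_t-\Theta_0=\frac12(M_t-\hat M_t)$, where $M$ and $\hat M$ are the Dynkin martingales of $\Theta$ for the
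process and for its time reversal on $[0,t]$. By Lemma~\ref{lem:mass} and a union bound over jumps, there is an
$N\lesssim1/h$ such that $\calN\le N$ up to time $2h^{-2}$, except with probability $e^{-2B}$. On this event both
predictable variations are at most $Cw^6Nt$.

A martingale with jumps at most $J$ satisfies
$\bbP(M_t\ge a,\langle M\rangle_t\le v)\le\exp(-a^2/(2v+2aJ))$; see \cite[Lemma~2.1]{vdG}. Fix a small constant
$c_1$, and take $T'=q^{-C}h^{-2}$ with $C$ large. The stationary probability of
$\Theta_t-\Theta_0\ge c_1h^{-2}$ is then at most $3e^{-2B}$. Multiplying by $e^B$, we see that typically
$\Theta(\psi_t)\le c_1h^{-2}$.

Since the density of $\psi_t$ is decreasing, every Peierls estimate obtained by lowering the surface holds for
$\psi_t$. In particular, typically no site is enclosed by $D$ short loops which are higher inside. So typically
$\{\psi_t>U+4D\}$ has at most $c_1h^{-2}$ sites in $B(x,3/h)$. Then there is an $r\in[1/h,2/h]$ such that at most
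$1/(4h)$ edges separate these sites in $B(x,r)$ from the complement of $B(x,r)$.

\subsection{There are no tall peaks}
Suppose in addition that $\psi_t(x)\ge U(x)+10D$. For $4D<k\le10D$, let $S_k$ be the component of $x$ in
$\{\psi_t\ge U+k\}\cap B(x,r)$, with its holes filled, and let $p_k$ be its perimeter. If $S_k$ reaches the
circle, then $p_k\ge1/h$. So in all cases at most a quarter of its boundary lies on the circle. Among these
nested sets choose $J=\fl{q^3}$ whose diameters lie in one interval $[d,2d]$, and lower the surface by one on each
of them.

A boundary edge on the circle costs at most one unit of mass, and any other boundary edge saves one. The only
exceptions are the $O(d)$ edges across which $U$ jumps, where the total saving is smaller by at most two. So the
mass decreases by at least $\frac12\sum p_k-Cd\ge\frac13\sum p_k$. The potential increases by at most
$h\sum|S_k|\le C\sum p_k$. There are at most $C^p$ simple loops of length $p$ around $x$. Hence the probability of
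this situation is at most $\big(\sum_{p\ge6}C^pe^{-\beta p/3}\big)^J\le e^{-J}$, which is negligible. This proves
Proposition~\ref{prp:upper}. \qed

\appendix
\section{From finite to infinite time}\label{app:iteration}

\begin{lemma}\label{lem:iterate}
Let $V$ be a height function, $h^{-1}\le T\le h^{-3}$, and let $\gamma$ be an integer with $|\gamma|\le T$.
Suppose that $\phi_0\ge V$ implies $\bbP(\phi_T(x)<V(x)+\gamma)\le h^{100}$ for all $x$. Then $\phi_0\ge V$
implies $\liminf\phi_t(x)/t\ge(\gamma-\frac12)/T$ almost surely. The same holds for $-\phi_t$ in place of
$\phi_t$, with $-V$ a height function.
\end{lemma}

\begin{proof}
Tile the plane by squares $Q$ of side $h^{-8}$, and let $3Q$ be the union of $Q$ and its eight neighbours. Call
$V+i\gamma-\phi_{iT}$ the \emph{deficit} at time $iT$. An interval $[iT,(i+1)T]$ is \emph{bad} for $Q$ in two
cases: if the process restarted from $V$ at time $iT$ ends below $V+\gamma$ somewhere in $3Q$, or if a chain of
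clock rings ending in $3Q$ covers a distance $h^{-4}$. This has probability at most $h^{83}$.

After an interval which is not bad, the deficit at a site of $3Q$ is at most the previous maximum within distance
$h^{-4}$. This follows from monotonicity and invariance under adding integers. During a bad interval the deficit
increases by at most $\xi_i$, defined as $|\gamma|$ plus the largest number of rings at a site of $3Q$. Put
$\xi_i=0$ for the other intervals. The $\xi_i$ are independent, and $\bbE e^{\xi_i/T}\le1+h^{30}$ by
Cauchy--Schwarz.

Let $N=\lceil10T\rceil$, and let $Z_n(Q)$ be the maximal deficit in $Q$ at time $nNT$. Since $Nh^{-4}\le h^{-8}$,
\[
Z_{n+1}(Q)\le\max_{Q'\subset3Q}Z_n(Q')+\sum_{i=nN}^{(n+1)N-1}\xi_i ,
\]
and the sum is independent of the maximum. Hence $\bbE e^{Z_n(Q)/T}\le18^n$. By the Borel--Cantelli lemma,
$Z_n(Q)\le4nT\le\frac25nN$ for all large $n$. Between the times $nNT$, the height at $x$ changes by at most the
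number of rings at $x$, which is $o(n)$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\fl{\theta/2\pi}\ge\fl{u_0}$. Lemma~\ref{lem:iterate} and Proposition~\ref{prp:lower} give
$\liminf\phi_t(x)/t\ge(D-\frac12)/T$. Applied to $-\phi_t$ with Proposition~\ref{prp:upper}, the lemma gives
$\limsup\phi_t(x)/t\le(10D+\frac12)/T'$.
\end{proof}

\end{document}
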